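# Robust symplectic dynamics that are neither quasi-periodic nor chaotic

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension, for an open and dense set of symplectomorphisms with a non-degenerate elliptic point, a set of positive volume is filled by odometers with zero Lyapunov exponents. Hence invariant tori and chaotic orbits typically do not fill the phase space. The same maps have high local emergence, which solves a problem of Berger and Turaev. The proof constructs symplectic maps that compute their own renormalization and cancel every small perturbation.

## 1. Introduction

Phase portraits of Hamiltonian systems show two kinds of motion: quasi-periodic and chaotic. Kolmogorov [Ko] raised the possibility that motions with finitely many frequencies and motions with Lebesgue spectrum are the only typical ones. A modern form of this picture is that, in a typical system, almost every point lies on a quasi-periodic torus or has a positive Lyapunov exponent. We prove that this dichotomy fails, for area-preserving maps and in every higher dimension.

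Let $(M,\omega)$ be a compact symplectic manifold of dimension $2n\ge2$. Let $\mathrm{Symp}^\infty_{el}(M)$ be the open set of smooth symplectomorphisms with a non-degenerate elliptic periodic point, as in [BT25]. We call a property **openly typical** if, for every compact parameter manifold, it holds at every parameter for an open and dense set of smooth families in $\mathrm{Symp}^\infty_{el}(M)$. Such a property is Kolmogorov typical, and it holds on an open and dense set of maps.

### 1.1. A third kind of motion

An *odometer* is the translation by $1$ on an infinite inverse limit of finite cyclic groups. A **limit-periodic set** is an invariant Cantor set on which every orbit closure is an odometer and all Lyapunov exponents vanish. Its points are not periodic, lie on no quasi-periodic torus, and are outside the Pesin region.

**Theorem A.** *Having a limit-periodic set of positive Lebesgue measure is openly typical.*

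Let $\mathsf e(x)$ be the limit of the empirical measures of $x$, so that $\mathsf e_*\mathrm{Leb}$ is the ergodic decomposition. A map has **high local emergence** if, for the Kantorovich–Wasserstein distance,
$$\limsup_{\varepsilon\to0}\frac{\log \mathsf e_*\mathrm{Leb}\,\big(B(\mathsf e(x),\varepsilon)\big)}{\log\varepsilon}=\infty\tag{1.1}$$
on a set of positive measure.

A property is *openly localizable* [BT25] if every nonempty open $U\subset M$ supports symplectomorphisms $g$ close to the identity such that the property holds near each $f$ having an iterate equal to $g$ on $U$. Problem 1.9 of [BT25] asks whether high local emergence follows from countably many such properties. One suffices.

**Theorem B.** *High local emergence is openly localizable and openly typical.*

### 1.2. The main theorem

A symplectic embedding $g$ of the closed unit ball $\mathbb B$ into $\mathbb R^{2n}$ is a *renormalized iteration* of $f$ if $h_0\circ g=f^p\circ h_0$ on $\mathbb B$, for some $p\geq 1$ and some conformally symplectic embedding $h_0$ of $\mathbb B\cup g(\mathbb B)$.

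**Theorem C (Main).** *For every $n\ge1$ there are $r<\infty$ and a nonempty $C^r$-open set $\mathcal U$ of symplectic embeddings $\mathbb B\to\mathbb R^{2n}$ with the following property. Every $f$ with a renormalized iteration in $\mathcal U$ has a limit-periodic set of positive measure, and (1.1) holds at almost every point of this set.*

The set $\mathcal U$ contains polynomial maps, so the phenomenon also occurs on open sets of analytic maps.

*Proof of Theorems A and B.* By [BT25, Prop. 1.5], having a renormalized iteration in a given nonempty open set is openly localizable. By [BT25, Thm E(2)], openly localizable properties are openly typical. ∎

Theorem C does not depend on [BT25]. We construct piecewise polynomial maps $F_k$, called machines. In every small perturbation of $F_k$, a fraction $1-O(k^{-2})$ of the volume is occupied by towers whose return maps are still smaller perturbations of $F_{k+1}$ (Theorem 3.1).

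Most of the volume of $F_k$ lies in reservoirs, where small blocks circulate in a tight packing. Once per cycle a block enters a Turing machine, which applies a long word of shears to it. This word imprints copies of $F_{k+1}$ on the block. All the motions are arranged so that the first-order effect of any perturbation cancels.

### 1.3. State of the art

**Regular and chaotic motions.** KAM theory gives robust sets of positive measure filled by tori. Positive metric entropy is dense near elliptic points [BT19, BT25], and recent preprints establish it for the standard map at large parameters [Op, Sl]. Zero and non-zero exponents coexist in special examples [CHPZ], and zero exponents are $C^1$-generic among non-Anosov area-preserving maps [Bo]. Generic Hamiltonians have solenoids [MM], but that result gives no lower bound on their measure. The Anosov–Katok method [AK] produces many other motions on sets of positive measure, without robustness. I know of no earlier open set of symplectic maps on which the dichotomy was shown to fail.

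**Emergence.** Emergence of maximal order is generic [BB] and Kolmogorov typical [BT25] near elliptic points. In those works it is carried by KAM tori, where the local dimension is finite. High local emergence was known for the pseudo-rotations of Berger and of Delaporte; see the survey [Be].

**Self-simulation and error cancellation.** Several ideas below come from other fields. Hierarchical self-simulation is due to Gács [Ga]; see also [DRS]. The coding of Turing machines by piecewise affine maps is Moore's [Mo]. Cancelling unknown systematic errors by conjugation is the principle of dynamical decoupling and of corrected quantum gates [VKL, KV]. Hiding a counter behind parities is a form of masking [ISW].

## 2. Cancellation of polynomial noise

Write $z=(x,y)\in\mathbb R^n\times\mathbb R^n$, $Q=[-1,1]^{2n}$ and $J(x,y)=(y,-x)$. An *$x$-shear* is a map $X_V(x,y)=(x,y+\nabla V(x))$, and a *$y$-shear* is a map $J^{-1}X_VJ$. Potentials $V$ are polynomial unless stated otherwise.

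Let $\mathfrak h$ be the Lie algebra of polynomial Hamiltonian vector fields. Let $\mathfrak h_d$ consist of those of degree at most $d$, and $\mathfrak v$ of the fields $(0,\nabla V(x))$. Let $\hat{\mathfrak h}$ be spanned by $\mathfrak h$ and the Euler field.

Replace each factor $f_t$ of a composition by $f_t\circ(\mathrm{id}+\varepsilon v_t)$. To first order, the composition is multiplied on the right by
$$\mathrm{id}+\varepsilon\sum_tW_t^*v_t,\qquad W_t=f_{t-1}\circ\dots\circ f_0 .$$
We call $v_t$ the **noise** of $f_t$, and $\sum W_t^*v_t$ the noise of the composition. Words are read in the order of execution.

The homogeneous components of $\mathfrak h$ are non-trivial, pairwise non-isomorphic, absolutely irreducible $\mathfrak{sp}_{2n}$-modules. This gives the following standard facts, over $\mathbb Q$ and over $\mathbb R$:

- $\mathfrak h$ is simple, and the endomorphisms of its adjoint module are scalars;
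- $\mathfrak h_d=[\mathfrak{sp}_{2n},\mathfrak h_d]$;
- $\mathfrak h$ is generated by the fields $H_1,\dots,H_I$ with Hamiltonians $x^\alpha,y^\alpha$, $1\le|\alpha|\le3$.

Fix $m$. Let $\mathcal J$ be the connected manifold of $(m+1)$-jets at $0$ of symplectic germs, with arbitrary value at $0$. Every jet is that of a word in shears, rational if the jet is. Indeed, shears generate the affine symplectic group, the flows of the powers $(a\cdot z)^j$ are linearly conjugate to shears, and these powers span the polynomials. By Chow's theorem, real potentials of degree at most $3$ also suffice.

**Lemma 2.1.** *Every derivation of $\mathfrak h$ has the form $H\mapsto[H,Y]$ for a unique $Y\in\hat{\mathfrak h}$. If $Y$ commutes with $\mathfrak v$, then $Y\in\mathfrak v$.*

*Proof.* The first assertion is classical. By the Poincaré lemma, after subtracting $[\cdot,Y]$ for a polynomial field $Y$, the derivation vanishes on constant fields. It then sends linear fields to constant ones. By Whitehead's lemma, adding a constant to $Y$ makes it vanish on linear fields too. By induction it sends each further homogeneous component equivariantly to the constants, hence to $0$.

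Since $Y$ normalizes $\mathfrak h$, the form $L_Y\omega$ is $\mathfrak h$-invariant, so it is a constant multiple of $\omega$. Finally, a field commuting with $\mathfrak v$ has the form $(0,b(x))$, and such a field is in $\hat{\mathfrak h}$ only if $b$ is a gradient. ∎

### 2.1. Designs

Let $\Gamma$ be the finite group generated by the quarter turns of the planes $(x_i,y_i)$. It preserves $Q$.

**Lemma 2.2.** *For all $d,m$ there are $N$ and rational words in shears $\varphi_p$, $p\in\{0,\dots,N-1\}^{2n}$, such that $\varphi_p(0)=p$, $D\varphi_p(0)\in\Gamma$, and*
$$\sum_p\varphi_p^*v=O(|z|^{m+1})\quad\text{for all }v\in\mathfrak h_d .$$

*Proof.* Tile the index set by at least $|\Gamma|$ cubes of side $2^{d+1}$. Choose $B_p\in\Gamma$ constant on each cube and taking every value. Put $A_p=\pm B_p$, with the Thue–Morse sign of the first coordinate of $p$. Prouhet's identity gives $\sum A_p^{-1}v(p)=0$. So the maps $p+A_pz$ work at order $0$.

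Suppose that, for Hamiltonians $h$ of degree at most $d+1$, the first non-constant term of $\sum h\circ\varphi_p$ has degree at least $j+1\ge2$. Compose $\varphi_p$ on the right with the time-one map of a homogeneous Hamiltonian $K_p$ of degree $j+2$. This adds
$$\sum_p dh(p)\,A_pJ\nabla K_p(z)$$
to the term of degree $j+1$. It suffices to show that every linear map from Hamiltonians modulo constants to forms of degree $j+1$ arises in this way.

A linear form on the space of these maps can be identified, by evaluation on the powers $(a\cdot z)^{j+1}$, with a polynomial $T(p,a)$ modulo functions of $a$. If it kills the image, the choice $K_p=(a\cdot z)^{j+2}$ gives
$$\partial_pT(p,a)\,A_pJa=0.\tag{2.1}$$
For each $B\in\Gamma$, the polynomial $p\mapsto\partial_pT(p,a)BJa$ has degree at most $d$ and vanishes on one of our cubes. So it is zero. For generic $a$ the vectors $BJa$ span $\mathbb R^{2n}$. Hence $T=0$. ∎

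We call $(\varphi_p)$ a *design*. For $T=\sum v_i\otimes\chi_i\in\mathfrak h\otimes\mathfrak h_m^*$, define a function on $\mathcal J$ by
$$\Lambda_T(\varphi)=\sum\chi_i(j^m\varphi^*v_i),$$
where $j^m$ denotes the Taylor polynomial at $0$.

**Corollary 2.3.** *If $\Lambda_T\ge0$ on $\mathcal J$, then $T=0$.*

*Proof.* The cancellation in Lemma 2.2 survives translation on the left and composition on the right with a germ fixing $0$. So each jet belongs to a finite family on which $\Lambda_T$ sums to zero, and $\Lambda_T=0$. Differentiating along the right compositions used above gives (2.1) for the top-degree component of $T$, at all points $p$ and for all symplectic matrices. So this component vanishes. ∎

### 2.2. Words that cancel their own noise

Let $\mathcal A$ be the set of $x$- and $y$-shears with potentials $\pm x^\alpha/4$, $1\le|\alpha|\le3$. Let $\iota$ be an extra letter that acts as the identity.

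**Lemma 2.4.** *For all $d,m$ there is a word in $\mathcal A\cup\{\iota\}$, beginning with $\iota$ and equal to the identity, whose noise is $O(|z|^{m+1})$ whenever each letter has a fixed noise in $\mathfrak h_d$.*

*Proof.* The group generated by $\mathcal A$ contains $\mathrm{diag}(2,1/2)$ in each plane, hence all cubic shears with dyadic coefficients. Its jets are therefore dense in $\mathcal J$.

For a word $w$ equal to the identity, let $\nu(w)$ be the linear map sending the noises of the letters to $j^m$ of the noise of $w$. These rational vectors form an additive semigroup. Let $\chi$ be a linear form that is non-negative on it. Execute a word $\varphi$, then $w$ many times, then $\varphi^{-1}$. This gives $\Lambda_T(\varphi)\ge0$ for a tensor $T$ that depends only on $\chi,w$ and satisfies $\Lambda_T(\mathrm{id})=\chi(\nu(w))$. By Corollary 2.3, $\chi(\nu(w))=0$.

The convex cone generated by the semigroup is thus a vector space. By rationality, $k_0\nu(\iota)+\sum k_i\nu(w_i)=0$ for some positive integers $k_i$. Concatenate the corresponding words. ∎

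**Lemma 2.5.** *For each $d$ there is a linear map $Y:\mathfrak h_d^I\to\hat{\mathfrak h}$ with the following property. For every rational $H\in\mathfrak h$, some rational Lie polynomial $P$ satisfies, for all $v\in\mathfrak h_d^I$,*
$$P(H_1+\varepsilon v_1,\dots,H_I+\varepsilon v_I)=H+\varepsilon[H,Y(v)]+O(\varepsilon^2).$$

*Proof.* Work over $\mathbb Q$. On tuples of the form $v_i=[H_i,Y]$ with $Y\in\hat{\mathfrak h}$, put $Y(v)=Y$. There the formula holds for any $P$ representing $H$. Put $Y=0$ on a complement $\mathcal N$ of these tuples.

As $P$ ranges over the relations $P(H_1,\dots,H_I)=0$, the derivatives $dP|_{\mathcal N}$ form an $\mathfrak h$-submodule of $\mathrm{Hom}(\mathcal N,\mathfrak h)$. Suppose it is proper. Since $\mathfrak h$ is simple with scalar endomorphisms, all its elements vanish at some $v\in\mathcal N\setminus\{0\}$. Then $P(H_1,\dots,H_I)\mapsto dP(v)$ is a well-defined derivation, which contradicts Lemma 2.1 and the choice of $\mathcal N$.

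So the submodule is everything. Any representative of $H$ can therefore be corrected by a relation to obtain $dP|_{\mathcal N}=0$. ∎

### 2.3. Walking back and forth

The next lemma will cancel the noise of a computation. A **walk** is a path in $\{0,1,2\}$ that starts at $0$ and makes steps $\pm1$, together with a potential $V_j$ of degree at most $m+2$ for each visit $0\le j\le s$. Its map is
$$X_{V_s}J^{\pm1}\cdots J^{\pm1}X_{V_0},$$
with the signs of the steps. The steps $i\to i+1$ and $i+1\to i$ carry noises $v_i,\bar v_i\in\mathfrak h_d$ respectively. The shears carry none.

For $v=(v^x,v^y)\in\mathfrak h$, put $\Pi v=-(0,v^y(x,0))\in\mathfrak v$.

**Lemma 2.6.** *For all $d,m$ there is a walk from $0$ to $1$, with real algebraic coefficients, such that:*

1. *its map is $J+O(|z|^{m+2})$;*
2. *its noise is $J^*\Pi v_1-\Pi v_0+O(|z|^{m+1})$ for all $v_0,v_1,\bar v_0,\bar v_1$;*
3. *the $x$-coordinates $\xi_0,\dots,\xi_s$ of the orbit of $0$ are distinct, except that $\xi_0=\xi_s=0$.*

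*Proof.* Let $\nu(\pi)\in\mathrm{Hom}(\mathfrak h_d^4,\mathfrak h_m)$ be the truncated noise of a walk $\pi$. A *loop* is a walk ending at $0$ with the identity jet. The noises of loops form a semigroup $\mathcal S$.

A walk is *regular* if its final jet depends submersively on its potentials. Every jet can be reached at every vertex. By Sard's theorem, followed by prolongation, it can be reached by a regular walk. The regular loops over a given path form a manifold. Let $\Sigma$ be the sum of the images of $d\nu$ on all these manifolds. By concatenation, $d\nu$ has image $\Sigma$ at some regular loop $\pi_*$.

Write a linear form $\chi$ on noises as $(T_0,T_1,\bar T_0,\bar T_1)$. Crossing edge $i$ and returning, from the jet $\varphi$, adds $\Lambda_{T_i+J^*\bar T_i}(\varphi)$ to $\chi\nu$. If both tensors $T_i+J^*\bar T_i$ vanish, then $\chi\nu$ changes sign when a walk is reversed.

**First step: the annihilator of $\Sigma$.** Suppose that $\chi$ vanishes on $\Sigma$. Then $\chi\nu$ is locally constant on regular loops. Inserting a return trip shows that $\Lambda_{T_i+J^*\bar T_i}$ is constant, so these tensors vanish by Corollary 2.3.

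Now join two regular walks with the same end into a loop. We see that on regular walks ending at $i$, the value $\chi\nu$ is locally a smooth function $U_i$ of the final jet, well defined up to an additive constant. The functions $U_i$ are locally invariant under $x$-shears, and
$$U_{i+1}(J\varphi)-U_i(\varphi)=\Lambda_{T_i}(\varphi)+\text{const}.$$

Let $\hat H$ be the field induced on $\mathcal J$ by $H\in\mathfrak h$, so that $\hat H\Lambda_T=\Lambda_{[H,T]}$. We have $\hat HU_0=0$ for $H\in\mathfrak v$, and $\hat HU_0=-\Lambda_{[H,T_0]}$ for $H\in J^*\mathfrak v$. These fields generate $\mathfrak h$. Hence $\hat HU_0=\Lambda_{\delta(H)}$ for all $H$, and by Corollary 2.3 the components of $\delta$ are derivations.

Lemma 2.1 gives $U_0=\Lambda_{S_0}+\text{const}$ with $S_0\in\mathfrak v\otimes\mathfrak h_m^*$. The displayed relation and invariance under shears then give the same form for $U_1$ and $U_2$. Thus
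$$T_i=J^*S_{i+1}-S_i,\qquad \Pi T_i=S_i\qquad(i=0,1).$$
By telescoping, a walk ending at vertex $i$ with jet $\varphi$ has $\chi\nu=\Lambda_{S_i}(\varphi)-\Lambda_{S_0}(\mathrm{id})$. Therefore $\mathcal S\subset\Sigma$. Also, the noise required in (2) differs from that of the single step $0\to1$ by an element of $\Sigma$.

**Second step: $\mathcal S=\Sigma$.** Suppose $\chi\ge0$ on $\mathcal S$. Repeating a return trip gives $\Lambda_{T_i+J^*\bar T_i}\ge0$, so these tensors vanish. By reversal, $\chi=0$ on $\mathcal S$. Hence $\mathcal S$ generates $\Sigma$ as a convex cone.

Moreover, $\mathcal S$ contains a ball of $\Sigma$ around $\nu(\pi_*)$. Write $-\nu(\pi_*)=\sum c_is_i$ with $c_i\ge0$ and $s_i\in\mathcal S$. Add $k$ copies of the ball to $\sum\lfloor kc_i\rfloor s_i$. This gives balls in $\mathcal S$ with bounded centres and unbounded radii, so $\mathcal S=\Sigma$.

**Third step: distinct positions.** Concatenate three copies of $\pi_*$, a suitable loop, and the step $0\to1$. This achieves (1) and (2), and the nearby solutions form a manifold.

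An interior position $\xi_j$ can be varied without changing the other positions or the final jet: translate the argument of $V_j$ and add linear terms to $V_{j\pm1}$. Given $i\ne j$, compensate the resulting variation of $\nu$ inside a copy of $\pi_*$ that has neither visit in its interior. So $\xi_j-\xi_i$ has non-zero differential on the manifold of solutions, and a generic solution satisfies (3).

All the conditions are semialgebraic over $\mathbb Q$, so there is an algebraic solution. ∎

## 3. The machines

**Conventions.** The *level* $k$ is a large integer, and $R=2^k$. The letter $C$ denotes constants that depend **only on $n$**. The smoothness $r$ is chosen large compared with all of them. Constants in $O(\cdot)$ may depend on $r$ and on other fixed data, but not on $k$ or on the perturbation. Put
$$m=r^2,\qquad\eta=\eta_k=R^{-m},\qquad\sigma=R^{-3},\qquad\tau=2^{-\lfloor\gamma k\rfloor}.$$

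The data are chosen in the following order. First take the walk of Lemma 2.6 for $(r-1,m)$. It determines two degrees $d,d'$ in Section 5. Then take the design of Lemma 2.2 for $(d',m)$. Finally choose $\gamma>0$ and a program $e$ in Section 4.

The number of *colours* is $D=D_k=j$ for $k_j\le k<k_{j+1}$, where $k_j=2^{3^j}$.

A **machine** consists of finitely many copies of $Q$, called *boxes*, and finitely many *moves* $(P,f)$. Here $P$ is a closed rectangle in a box, and $f$ is a polynomial symplectomorphism sending $P$ into a box. We impose two conditions at level $k$.

- In each box the domains are *separated*: their $x$-projections, or their $y$-projections, lie in rectangles at mutual distance at least $k^{-4}$. The same holds for the images.
- Each $f$ is a word of $O(1)$ shears whose degrees and coefficients are $O(1)$.

An **$\eta$-perturbation** replaces each $f$ by a symplectic map $f\circ(\mathrm{id}+v)$ with $\|v\|_{C^r(P)}<\eta$. It is injective on the union of the domains.

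We now construct $F_k$.

### 3.1. The tape

The machine will act on a variable $Z=(\xi,\upsilon)\in\mathbb R^{2n}$ by words in two alphabets:

- $\mathcal A_1$ is $\mathcal A$, acting in the coordinate $\sigma^{-2}Z$;
- $\mathcal A_2$ consists of the shears $\exp(\pm\tau H_i)$, acting in the coordinate $\zeta=\sigma^{-3}Z$.

In the coordinate $Z$, a letter $w$ is $J^{-s(w)}X_VJ^{s(w)}$, where $s(w)\in\{0,1\}$ and $V$ has degree at most $3$ and coefficients $O(\sigma^{-3})$.

Let $q$ be the least prime with $L:=q^2\ge C_1k$, where $C_1$ is fixed in §4.3. Fix a universal Turing machine. Run with $L$ work cells on the input $(e,k)$, the program $e$ prints a word $w_1\dots w_{t_*}$. If it overflows, loops, or prints at least $2^L$ letters, we declare the word empty.

A *state* is a triple $c=(t,i,s)$ with $0\le t\le t_*$, $0\le i<2^L$ and $0\le s<4$. States are ordered lexicographically and cyclically. The *instruction* of $c$ is "port" if $c=0$, the letter $w_t$ if $t\ge1$ and $s=s(w_t)$, and "idle" otherwise.

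Index the bits of $i$ by the points of $\mathbb F_q^2$, and the bits of $t$ by the non-vertical lines $l$. The *tape* of $c$ lists, in fields of length $L$, its instruction, then $e,k,s,i$, and the masked bits
$$t_l+\sum_{j\in l}i_j\pmod 2.\tag{3.1}$$

Passing to the next tape is the restriction of a length-preserving bijection of binary strings, computable in linear space and independent of $r,e,k$. To define it, advance the counter and add the old and new instructions to the first field modulo $2$. Leave ill-formed strings unchanged.

By [LMT], such a bijection is computed by a reversible one-tape machine working between two end markers. Reversibility means that each control state is left either by a single shift or by rewritings of distinct symbols, and is entered in the same manner. We arrange that the machine writes its output backwards and leaves the tape on the right. Its running time is at most $R^C$.

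### 3.2. The processor

Identify the tape symbols with distinct points $a\in[-\frac14,\frac14]^n$, and fix a large integer $b$. Code a string by $\sum a_jb^{1-j}$. The part of the tape from the head rightwards is coded in $y$, and the left part in $-x$. Use one box for each control state.

A right shift is the move $(x,y)\mapsto(x/b-a,\ b(y-a))$ on $\{|y-a|\le1/b\}$. A left shift is its inverse, and a rewriting is a translation.

Let $o_c$ be the code of the tape of $c$. Let $\rho=\sigma^2b^{-L'}$, where $L'$ is the tape length. Represent the pair $(c,Z)$, with $Z$ bounded, by the point
$$(\sigma^2\xi,\ o_c+\rho\upsilon).$$
The Turing machine followed by $J$ sends $(c,Z)$ to $(c+1,JZ)$. This is the *forward unit*. A second set of boxes with the inverse moves is the *backward unit*.

On leaving either unit, a point goes through the following moves.

1. Branch according to the instruction, which is read in the first $O(1)$ symbols of $y$.
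2. Apply $(x,y)\mapsto(2x,y/2)$ along a chain of $O(k)$ boxes, until $x=c_0\xi$. Here $c_0$ is a small fixed power of $2$.
3. Branch according to the position $\xi_j$ of Lemma 2.6 to which $\xi$ is close, and apply $X_{V_j}$ to $Z$.
4. Merge into one of two chains undoing step 2, according to the direction of the next step of the walk. Merge the instruction branches and enter the corresponding unit.

The case $\xi\approx0$ in step 3 ends one walk and begins the next. There we apply the last shear of the walk, execute the instruction, and apply the first shear of the walk. A letter with potential $V$ is executed as $X_{V/2^L}$.

For the instruction "port" the circuit is cut open. Its exit leads to a box called the **section**, and its entrance is fed as described in §3.3.

In box coordinates the potentials are multiplied by $\sigma^2\rho$, so all these moves have bounded coefficients. We take their domains of fixed size, with fixed margins around the orbits just described.

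One walk advances the state by one and applies $J$ to small $Z$, up to $O(|Z|^{m+2})$. Since $J^4=\mathrm{id}$, the states with a given $t\ge1$ together apply $w_t$. So the processor applies the printed word between its entrance and its exit.

### 3.3. The reservoirs

Put $\Delta=2+k^{-2}$, $\lambda=2+k^{-3}$ and $z=\zeta/\theta$. In the coordinate $z$, place $D$ cubes of side $NR^2\Delta$ along the $x_1$-axis, starting at the origin, with gaps equal to their side. These are the **blocks**, one for each colour.

In the section each block is a rectangle. Choose $\theta\in[\frac12R^{-C_0},R^{-C_0}]$ and an integer $\ell\le Ck$ so that its area in each plane $(x_i,y_i)$ is $4\lambda^{-\ell}$. The constant $C_0$ is fixed in Lemma 4.1.

Each block has its own reservoir. Order the points $a\in\{\pm\frac12\}^n$, and call the first one $a_0$. The map
$$B_a(x,y)=(\lambda(x-a),\ a_0+y/\lambda)$$
sends the column $|x-a|\le1/\lambda$ onto the row $|y-a_0|\le1/\lambda$.

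A reservoir has boxes $E_0,\dots,E_\ell$ and $E'_0,\dots,E'_\ell$. It also has a **rest chain** of $4k^3$ boxes leading from $E_0'$ to $E_0$ by identity moves. For $j<\ell$:

- the last column of $E_j$ goes to $E_{j+1}$ by the corresponding $B_a$;
- every other column of $E_j$ is translated onto the next column in $E_j'$;
- the row of $E'_{j+1}$ goes to $E'_j$ by $B_{a_0}^{-1}$.

This is a counter with $\ell$ digits. Let $\Omega$ be the image of $B_{a_0}^\ell$, a rectangle with sides $2$ and $2\lambda^{-\ell}$. Placed in $E'_\ell$, it runs $2^{n\ell}$ times through the rest chain and arrives unchanged in $E_\ell$. In each rest box it sweeps the fraction
$$(2/\lambda)^{n\ell}=1-O(k^{-2})\tag{3.2}$$
of the volume.

Chains of $O(k)$ translations and bounded dilations stretch the blocks apart in $x$, branch, and bring each block from the section onto its $\Omega$. The inverse chains lead from the boxes $E_\ell$ to the entrance of the processor.

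This completes $F_k$. It has $4k^3D$ rest boxes and $O(kD)$ other boxes. A **pass** goes from the section through a reservoir and the processor back to the section. Its duration is $O(R^C)$ and does not depend on the colour.

### 3.4. The map to be printed

Divide each block into cubes of side $\Delta$. Write their integer coordinates as $NRu+Rp+u'$, where $u,u'\in\{0,\dots,R-1\}^{2n}$ and $p\in\{0,\dots,N-1\}^{2n}$. The cubes with given $(u,u')$ form a **cluster**. Its diameter is $O(1/R)$ times that of the block.

If $z_0$ is the centre of the cube $p=0$ of a cluster, put
$$\psi_p(z)=z_0+R\Delta\,\varphi_p\big(z/(R\Delta)\big).$$
Since $D\varphi_p(0)\in\Gamma$, the set $\psi_p(Q)$ is $O(1/R)$-close to the cube of side $2$ centred in cube $p$. Number these charts $\psi_0,\dots,\psi_{\rm last}$.

Let $\#F_{k+1}$ be the number of boxes of $F_{k+1}$. For each *type* $\beta\in\{1,\dots,D\}$, take $\lfloor R^{4n}/\#F_{k+1}\rfloor$ **copies** of $F_{k+1}$. Give the colour $\beta$ to all boxes of a copy of type $\beta$, with one exception: if $D_{k+1}=D_k$, the first quarter of its $i$-th rest chain gets colour $i$, for each $i$.

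All colours are used equally often. So we can assign to each box, in order, its own cluster in the block of its colour.

Define $G$ on the cluster of a box as follows. It equals $\psi_{p+1}\psi_p^{-1}$ on $\psi_p(Q)$ when $p$ is not last. For each move $(P,f)$ of the box, it equals $\psi_0'f\psi_{\rm last}^{-1}$ on $\psi_{\rm last}(P)$, where $\psi_0'$ belongs to the target box. Thus $G^{N^{2n}}$ simulates every copy.

Let $T_k$ be the duration of $N^{2n}$ passes.

**Theorem 3.1.** *For suitable $r,\gamma,e$ and all large $k$, let $g$ be an $\eta_k$-perturbation of $F_k$. Then each copy carries an $\eta_{k+1}$-perturbation $g'$ of $F_{k+1}$, and has an embedding $h$ of a neighbourhood of its boxes into the blocks of the section, such that:*

1. *The maps $h$ have disjoint images and are conformally symplectic with a common factor. On the domain of $g'$ we have $g^{T_k}h=hg'$, and there is no earlier return to these images.*
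2. *During this time the orbit makes $N^{2n}$ passes of the colour of its box, following the same moves as under $F_k$. The map $h$ on each box, and $g^th$ on each domain for $t\le T_k$, are $\frac12$-Lipschitz. Also $\|Dh^{-1}\|\le R^C$.*
3. *$T_k\sum_{\rm copies}\mathrm{Leb}\,h(\text{boxes})=(1+O(k^{-2}))\,\mathrm{Leb}(\text{boxes of }F_k)$. The rest chain takes a fraction $1-O(k^{-2})$ of the time of a pass.*

## 4. The program

### 4.1. From $G$ to polynomial flows

A *short flow* is a map $\exp(tH)$ in the coordinate $\zeta$, with $|t|\le1/R$. The field $H$ belongs to a finite set of rational elements of $\mathfrak h$, independent of $k$ and specified in the next proof.

**Lemma 4.1.** *On the complex $R^{-3/2}$-neighbourhood of its domain, in the coordinate $z$, the map $G$ is within $O(\eta^3)$ of a composition of $O(R^C)$ short flows. The partial compositions stay in $|\zeta|\le2$ and have derivative $O(R^C)$. These exponents do not depend on $C_1$.*

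*Proof.* **First step: piecewise shears.** A piecewise $x$-shear acts as $X_{V_j}$ over each of several rectangles of $x$-space, at mutual distance at least $k^{-5}$. Piecewise $y$-shears are defined likewise.

Sets with separated projections can be translated to prescribed distant positions on the diagonal $\{x=y\}$ by two piecewise shears with linear potentials. In such a position both projections are separated. Each set can then be cut further, or acted on by its own word of shears, simultaneously with the others.

Cut the grid into columns and then into cubes, and undo the charts $\psi_p$. Cut the last cube of each cluster into the domains of its moves, and apply these moves. Assemble the images by the inverse procedure.

This writes $G$ as a composition of $O(1)$ piecewise shears with $O(R^C)$ rectangles, all within $|z|\le R^C$. Each potential has degree $O(1)$ and is $O(R^C)$ on the unit neighbourhood of its rectangle.

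**Second step: bumps.** For a large integer $\kappa$, put
$$b_\kappa(x)=\prod_i(1+R^2x_i^2)^{-\kappa}.$$
Convolution with $b_\kappa$ is triangular and invertible on polynomials of the degrees concerned. For a potential $V$, solve $\tilde V*b_\kappa=V$. Poisson summation gives, near the rectangle and for $|\mathrm{Im}\,x|\le1/(4R)$,
$$V(x)=R^{-2n}\sum_{a\in R^{-2}\mathbb Z^n}\tilde V(a)\,b_\kappa(x-a)+O(e^{-R}).$$
Keep only the nodes within $R^{-1/2}$ of the rectangle. The error made near this rectangle, and the contribution near the other rectangles, are $O(R^{C-\kappa/2})$.

So, for large $\kappa$, each piecewise shear is approximated to the required accuracy by $O(R^C)$ commuting shears with potentials $c\,b_\kappa(x-a)$, where $c=O(R^C)$.

**Third step: flows.** Translate $a$ to $0$. The cotangent lift of $\dot x_i=-x_i^3$, run for time $R^2/2$, sends $x_i$ to $x_i/\sqrt{1+R^2x_i^2}$. Now dilate $x$ by $R/\theta$ and $y$ by the inverse factor. In the coordinate $\zeta$, the new positions $X_i$ satisfy
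$$1-X_i^2=(1+R^2x_i^2)^{-1}.$$
Apply the shear with potential $c\theta^2\prod(1-X_i^2)^\kappa$, and undo the three preceding maps. The result is exactly the bump shear.

We have used translations and the Hamiltonians $\sum x_i^3y_i$, $\sum x_iy_i$ and $\prod(1-x_i^2)^\kappa$. For $y$-shears we use their conjugates by $J$. Throughout, $y=O(R^C)$ in the coordinate $z$, with $C$ independent of $\theta$. So a large $C_0$ keeps the orbits in $|\zeta|\le2$. All times and derivatives are $O(R^C)$. Subdivide the flows into short ones. ∎

### 4.2. From flows to letters

**Lemma 4.2.** *Given $d$, there is $\gamma>0$ with the following property. Each short flow $\varphi$ is within $O(\eta^3)$, on the complex ball $|\zeta|\le3$, of a word of length $O(R)$ in $\mathcal A_1\cup\mathcal A_2$. Its partial compositions stay in $|Z|=O(\sigma)$ and have derivative $O(R^C)$.*

*Suppose each letter has a fixed noise in $\mathfrak h_d$. Suppose these noises, and those of the pairs $aa^{-1}$ with $a\in\mathcal A_2$, are $O(\epsilon)$ on the complex ball $|Z|\le\sigma^2$. Then the noise of the word is*
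$$\varphi^*Y-Y+O(\epsilon\eta^2).\tag{4.1}$$
*Here $Y\in\hat{\mathfrak h}$ is independent of $\varphi$, has degree bounded in terms of $d$, and is $O(\epsilon R^C)$ on $|\zeta|\le3$.*

*Proof.* **First step: inverses.** Let $a_i=\exp(\tau H_i)$. Apply Lemma 2.4 at scale $\sigma^2$, with the pair $a_ia_i^{-1}$ in the role of $\iota$ and a degree large enough for its noise. Inside such a pair, $Z$ reaches at most $O(\sigma)$.

Remove the first letter of the resulting word. We get a word $\bar a_i$ equal to $a_i^{-1}$. The noise of $a_i\bar a_i$ is $O(\epsilon R^C\sigma^m)$ for bounded $\zeta$, and $\sigma^m=\eta^3$.

Since $\mathrm{ad}\,H_i$ is locally nilpotent, the noise of $a_i$ can be written as $\int_0^\tau\exp(sH_i)^*v_i\,ds$. Here $v_i\in\mathfrak h$ has bounded degree and size $O(\epsilon R^C)$. Up to the error above, a word in $a_i,\bar a_i$ therefore has the same map and noise as the corresponding word in $\exp(\pm\tau(H_i+\varepsilon v_i))$.

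**Second step: Lie polynomials.** We use a standard consequence of the Campbell–Hausdorff formula and the Malcev correspondence. For each rational Lie polynomial $P$ and each order, some group word in the $e^{X_i}$ has logarithm $MP(X)$ up to that order, for a positive integer $M$. For holomorphic fields $X_i=O(\tau)$, the error is an arbitrarily high power of $\tau$.

Choose $d_0\geq1$ such that $\mathfrak h_{d_0}$ contains the fields of the short flows. For $H$ in a rational basis of $\mathfrak h_{d_0}$, take $P$ from Lemma 2.5, with homogeneous parts $P_j$. Raise the word for $P_j$ to the power $\tau^{1-j}$. This approximates $\exp(M\tau P_j)$, and we may take $M$ common to all $j$. Next apply the same fact to the sum of these fields.

We obtain a word of length $O(\tau^{-\deg P})$ that approximates
$$\exp\big(M'\tau P(H_i+\varepsilon v_i)\big)$$
to any prescribed order in $\tau$, uniformly for complex $\varepsilon$ with $\|\varepsilon v\|\le1$. By Cauchy's estimate in $\varepsilon$, it approximates $\exp(M'\tau H)$ with noise of the form (4.1). This form is preserved by products and inverses.

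**Third step: real times.** Since $\mathfrak h_{d_0}=[\mathfrak{sp}_{2n},\mathfrak h_{d_0}]$, each rational $H\in\mathfrak h_{d_0}$ is a homogeneous Lie polynomial of any degree $j$ in the basis. Bounded words in the preceding words thus give $\exp(M''\tau^jH)$, for $j$ up to any fixed order.

Expand $t/M''$ in base $1/\tau$ and multiply the corresponding powers. The length is $O(\tau^{-1-\max\deg P})$, and this exponent does not depend on the order of approximation. Choose $\gamma\le1/(1+\max\deg P)$, and then take the order large. ∎

### 4.3. Self-reference

The machine $F_{k+1}$ depends on the program only through the code $o_0$ of its initial tape. Its moves are given explicitly in terms of $(e,k)$, and listing them does not require running the program.

Consider the algorithm that, on input $(e,k)$, prints the word supplied by Lemmas 4.1 and 4.2 for the corresponding $G$. Its text includes the finitely many rational and algebraic data from Section 2. It runs nested loops over shears, rectangles, nodes, short flows and letters. These counters occupy at most $Ck$ cells for large $k$.

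The remaining task is to compute the digits of the flow times. They are obtained from the counters and the coefficients of $F_{k+1}$ by arithmetic on numbers with $O(k)$ digits, in a circuit of depth polylogarithmic in $k$. This includes powers, square roots, fixed algebraic numbers and $\pi$, computed by repeated squaring, Newton's method and series. If digits are recomputed when needed rather than stored, this takes polylogarithmic space.

Hence the algorithm uses at most $Ck$ cells and prints at most $R^C$ letters for large $k$. The constant $C$ is independent of $r$ and $C_1$. Fix $C_1>C$, and let $e$ be the text of this algorithm. Then, for every large $k$, the processor of $F_k$ prints $G$.

## 5. Proof of Theorem 3.1

**First step: the reference orbit.** Fix a move $(P,f)$ of a copy, and let $U$ be the complex $R^{-2}$-neighbourhood of $P$. Follow $\psi_0(U)$ through $N^{2n}$ passes of $F_k$. At the end of each walk, each word of Lemma 4.2 and each piecewise shear, replace the map obtained by its exact model.

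This gives holomorphic maps $\Phi_t$ on $U$, for $0\le t\le T_k$, with
$$\Phi_0=\psi_0,\qquad\Phi_{T_k}=\psi_0'f,\qquad F_k\Phi_t=\Phi_{t+1}+O(\eta^2).$$
They are conformally symplectic with a common factor at least $R^{-C}$. Their real images stay at distance at least $R^{-C}$ from the boundaries of the domains of the moves.

In the processor, $\Phi_t(U)$ has diameter $O(\sigma)$. Elsewhere, $\Phi_t$ is an affine image of some $\psi_p$ and its derivatives are $O(R^{-2})$. There the image of the whole cluster has diameter $O(1/R)$.

**Second step: linearization.** Write each perturbed move as the unperturbed one composed with $\mathrm{id}+v$. Since it is symplectic, $L_v\omega$ is quadratic in $Dv$. So the Taylor polynomial of $v$ of degree $r-1$ at a point $a$ is within $O(\eta^2)$ of a field $v^a\in\mathfrak h_{r-1}$. We fix one such field for each $a$. Then
$$|D^i(v-v^a)(z)|=O(\eta|z-a|^{r-i}+\eta^2),\qquad i\le r.$$

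For each $t$ choose a *reference point* $a_t$. It must be within $O(\sigma)$ of $\Phi_t(P)$ in the processor, and within $O(1/R)$ elsewhere.

In the processor, Cauchy's estimates give $D^j\Phi_t=O(\sigma R^{2j})$, and $\sigma R^2=1/R$. In both cases the chain rule therefore gives, on the real $\frac12R^{-2}$-neighbourhood of $P$,
$$\|\Phi_t^*(v-v^{a_t})\|_{C^r}=O(\eta R^{C-r}+\eta^2R^{Cr}).$$
Since $m=r^2$, the second term is smaller than the first.

Define $\Psi_t$ by $g\Phi_t=\Phi_{t+1}\Psi_t$. Expanding the holomorphic local inverse of $\Phi_{t+1}$ gives
$$\Psi_t=\mathrm{id}+\Phi_t^*v^{a_t}+O(\eta R^{C-r})\quad\text{in }C^r.$$
The main term is $O(\eta R^{Cr})$ in $C^{r+1}$. So composing these $O(R^C)$ maps adds their main terms, without loss of derivatives:
$$g^{T_k}\Phi_0=\Phi_{T_k}\circ\Big(\mathrm{id}+\sum_t\Phi_t^*v^{a_t}+O(\eta R^{C-r})\Big)\quad\text{in }C^r.\tag{5.1}$$
This holds on the real $\frac14R^{-2}$-neighbourhood of $P$. The same estimate for partial compositions shows that $g$ follows the intended moves.

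It remains to compute the sum in (5.1). It is holomorphic, so by Cauchy's estimates we may neglect terms that are $O(\eta R^C\sigma^r)$ on $U$. This covers the effect of the replacements made in the first step. Consider one pass, starting with a chart $\psi$ and ending with $G\psi$.

**Third step: the noise of the computation.** Cut the dilation chains of §3.2 where the total dilation is $1/\sigma$. The moves on the side of the two units are *edge moves*. The other moves of the processor are *vertex moves*.

During an edge move, a bounded $Z$ displaces the point by $O(\sigma)$. Take as reference the point with the same tape and $Z=0$. The edge moves from $c$ to $c+1$ then have a total noise $v_c\in\mathfrak h_{r-1}$ in the coordinate $Z$, of size $O(\eta R^C)$. It depends arbitrarily on $c$, but it is the same at every crossing. The backward crossings likewise have a noise $\bar v_c$.

By Lemma 2.6, the walk starting at $c$ contributes $J^*\Pi v_{c+1}-\Pi v_c$, up to a negligible term. The instructions executed between walks are $x$-shears, which preserve the fields $\Pi v_c$. So these contributions telescope to
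$$(G\psi)^*\Pi v_0-\psi^*\Pi v_0.\tag{5.2}$$

**Fourth step: the noise of the letters.** During a vertex move, the tape displaces the point by $O(\sigma)$. Take as reference the point obtained by replacing $o_c$ with $0$, and $Z$ with the corresponding point of the orbit of $0$ under the walk.

Group together the vertex moves at the states $c=(t,i,s)$ with a given $t\ge1$. A state $c$ is visited only by the walks starting at $c-2$, $c-1$ and $c$. No letter is executed at $s=2,3$. So the value of $Z$ at each of these visits is determined by $w_t$, $i$, $s$, the position in the walk, and the value of $Z$ at the beginning of the letter.

Pull the noise of such a move back to the beginning of the letter. It becomes a polynomial of bounded degree in $Z$, $i$ and $o_c$. Its coefficients depend on $t$ only through $w_t$.

Write all bits as signs. The code $o_c$ is affine in the signs on the tape. So each monomial involves boundedly many bits of $i$ and boundedly many masked bits (3.1). Two lines share at most one point, and $q\to\infty$. Hence, if a masked bit occurs in a reduced monomial, some bit of $i$ occurs exactly once after substituting (3.1). The sum of that monomial over $i$ is zero.

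Consequently **the total noise of a letter depends only on that letter, and not on its place in the word**. It belongs to $\mathfrak h_d$, where $d$ depends only on $r$ and the walk. It satisfies the bounds of Lemma 4.2 with $\epsilon=\eta R^C$, because the orbits concerned stay in $|Z|=O(\sigma)$. By (4.1), the letters together contribute
$$(G\psi)^*Y-\psi^*Y.\tag{5.3}$$

The vertex moves with $t=0$ occur before or after the whole word. They contribute $\psi^*u'+(G\psi)^*u''$, where $u',u''\in\mathfrak h_d$ are independent of the cluster.

**Fifth step: the noise of the reservoirs.** Outside the processor, take as reference the orbit of the centre of the cluster. These moves contribute $\psi^*u'''$, where $u'''\in\mathfrak h_{r-1}$ depends only on the cluster.

Put $u=Y+\Pi v_0+u''$ and $\tilde u=u'+u''+u'''$. By (5.2) and (5.3), the noise of the pass is
$$(G\psi)^*u-\psi^*u+\psi^*\tilde u .$$
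The field $u\in\hat{\mathfrak h}$ is the same for all clusters. The field $\tilde u$ belongs to $\mathfrak h_{d'}$ with $d'=\max(d,r-1)$, and it is the same for all passes of a cluster. Both are $O(\eta R^C)$ on a neighbourhood of the cluster of comparable size.

Sum over the passes. By Lemma 2.2, $\sum_p\psi_p^*\tilde u=O(\eta R^{C-m})$, which is negligible. So the sum in (5.1) is $\Phi_{T_k}^*u-\Phi_0^*u$, up to negligible terms.

**Conclusion.** Put $h=\exp(u)\circ\psi_0$ on each box. Since $u\in\hat{\mathfrak h}$, these charts are conformally symplectic with a common factor. The change of charts removes the last sum, so
$$g':=h^{-1}g^{T_k}h=f\circ\big(\mathrm{id}+O(\eta R^{C-r})\big)\quad\text{in }C^r(P).$$
We have $r>C+1$ and $\eta_{k+1}=2^{-m}\eta_k$. So $g'$ is an $\eta_{k+1}$-perturbation for large $k$.

The intermediate returns to the section lie in the other cubes of the cluster, which gives (1). Item (2) follows from $D\Phi_t=O(1/R)$ and the bound on the conformal factor.

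The sets $\psi_p(Q)$ in use fill a fraction $1-O(k^{-2})$ of the blocks. By (3.2), the time spent in the rest chains alone gives the lower bound in (3). The sets $g^th(P)$, $0\le t<T_k$, are disjoint by (1) and injectivity. Also, the domains of $F_{k+1}$ fill a fraction $1-O(k^{-2})$ of its boxes. These two facts give the upper bound, and hence the last assertion of (3). ∎

## 6. Proof of Theorem C

### 6.1. The limit-periodic set

Fix a large level $k_*$, and place the boxes of $F_{k_*}$ far apart on the diagonal of $\mathbb R^{2n}$. As in Lemma 4.1, the machine is a composition of piecewise shears. Extend their potentials smoothly, and rescale so that the boxes lie inside $\mathbb B$.

Let $\mathcal U$ be the set of symplectic embeddings of $\mathbb B$ that restrict to $\eta_{k_*}$-perturbations of $F_{k_*}$. It is nonempty and $C^r$-open. Approximating the potentials shows that it contains polynomial maps.

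Let $g\in\mathcal U$. Iterating Theorem 3.1 gives a tree of perturbed machines. A machine at level $k$ has a composite chart $\mathsf H$, and one of its steps lasts $\mathsf T_k=\prod_{k_*\le j<k}T_j$ iterations of $g$.

Let $K_k$ be the union of the sets $g^t\mathsf H(P)$, over all level-$k$ machines, all their domains $P$, and $0\le t<\mathsf T_k$. These sets are compact and disjoint, with diameter $O(2^{-k})$. Both $K_{k+1}$ and $g(K_{k+1})$ lie in $K_k$. So $K=\bigcap K_k$ is compact, totally disconnected and forward invariant. Since $\sum k^{-2}<\infty$, item (3) gives
$$\mathrm{Leb}\,K>0.$$

There are infinitely many $k$ with $D_{k+1}\ne D_k$. At such a level each copy has a single colour, so the sequence of level-$k$ moves along its orbits is periodic. Divide the part of $K$ in this copy according to the value of $t<\mathsf T_{k+1}$. The resulting clopen sets are permuted cyclically, and each has diameter $O(2^{-k})$.

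Since $\mathsf T_k\to\infty$, every orbit closure is an odometer. In particular, $K$ is an invariant Cantor set.

One step of a perturbed machine has derivative $O(1)$, uniformly in $k$, and so does its inverse. The Lyapunov exponents on $K$ are therefore $O(1/\mathsf T_k)$ for every $k$. So they vanish.

If $h_0g=f^ph_0$, then $\bigcup_{i<p}f^ih_0(K)$ is a limit-periodic set for $f$ of positive measure.

### 6.2. Local emergence

Identify $K$ with $h_0(K)$. Fix a large $j$, and put $l=k_{j+1}-k_j\ge k_j^2$. There are $j$ colours at all levels $k_j\le k<k_{j+1}$.

Fix a machine at level $k_j$. A point $x\in K$ in its tower belongs to nested copies, with types
$$\beta(x)=(\beta_k)_{k_j\le k<k_{j+1}}.$$
The copies in a machine have equal volumes, and each type occurs equally often. By item (3), the points with a given $\beta(x)$ take a fraction $O(j^{-l})$ of the volume of this tower.

Let $S(x)\in\mathbb R^j$ list the frequencies of the colours among the level-$k_j$ passes of $x$. Let $S_k(i)$ be the corresponding vector for one level-$k$ pass of colour $i$. Then $S_{k_j}(i)$ is the $i$-th basis vector. For $k<k_{j+1}-1$, the colouring rule gives
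$$S_{k+1}(i)=(1-\vartheta_k)S_k(\beta_k)+\vartheta_kS_k(i).$$
Here $\vartheta_k\in[\frac15,\frac14]$ is the fraction of a level-$(k+1)$ pass spent in the first quarter of its rest chain. At the last level $k=k_{j+1}-1$, we have $S(x)=S_k(\beta_k)$.

Thus $S(x)$ is obtained by successive homotheties of ratios $\vartheta_k$ towards the vertices $\beta_k$ of a simplex. Distinct sequences $\beta(x)$ give vectors at distance at least $\frac12 5^{-l}$.

Take $j$ functions supported inside the section of the fixed machine, the $i$-th equal to $1$ on block $i$ and to $0$ on the other blocks. Transported to $M$, they have Lipschitz constants $2^{O(k_j^2)}$. Their averages along the $f^p$-orbit of $x$ are the entries of $S(x)$ divided by the duration of a pass, which is also $2^{O(k_j^2)}$.

We must pass from $f^p$ to $f$. The closure $X$ of the $f^p$-orbit of $x$ is minimal and uniquely ergodic. So each $f^i(X)$ equals $X$ or is disjoint from it. The image of the section meets $X$, and its diameter tends to $0$. For $j\ge j(x)$, it therefore misses those $f^i(X)$ that differ from $X$.

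The $f$-averages are then the $f^p$-averages multiplied by $p(x)/p$, where $p(x)$ counts the $i<p$ with $f^i(X)=X$. It suffices to work on each of the countably many Borel sets $K'\subset K$ on which $j(x)$ and $p(x)$ are constant.

Within $K'$ and one level-$k_j$ tower, distinct sequences $\beta(x)$ give measures $\mathsf e(x)$ at distance at least $2\varepsilon_j$, where
$$\varepsilon_j=5^{-l}\,2^{-O(k_j^2)}=e^{-O(l)}.$$
Summing over the towers, we get for every probability measure $\mu$
$$\mathrm{Leb}\{x\in K':d(\mathsf e(x),\mu)<\varepsilon_j\}=O(j^{-l}).$$
Integrate with $\mu=\mathsf e(y)$ over $y\in M$. By Fubini's theorem,
$$\int_{K'}\mathsf e_*\mathrm{Leb}\,\big(B(\mathsf e(x),\varepsilon_j)\big)\,dx=O(j^{-l}).$$

By Markov's inequality and the Borel–Cantelli lemma, for almost every $x\in K'$ the integrand is at most $j^{-l/2}$ for all large $j$. The quotient in (1.1) at $\varepsilon_j$ is then at least a positive constant times $\log j$. This proves (1.1) almost everywhere on $K$, and hence on its images under $f$. ∎
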